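\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Determinants of Fractional Laplacians]{An Isoperimetric Inequality for $\zeta$-Regularized Determinants of Fractional Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among all smooth, simply connected planar domains of given perimeter, the disk is the unique maximizer of the $\zeta$-regularized determinant of the restricted fractional Laplacian $(-\Delta)^{\alpha/2}$, for every $\alpha\in(0,2]$. The inequality comes with an explicit remainder in terms of the inradius. For $\alpha=2$, and without the remainder, this is a theorem of Osgood, Phillips, and Sarnak. Our proof uses no conformal mapping.

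We also show that the constant term in the heat trace equals $\alpha^2/24$ times the Euler characteristic, which ensures that the determinant exists, and that the disk minimizes the spectral $\zeta$-function at every point of $(0,1/\alpha)$.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The purpose of this paper is to solve the isoperimetric problem for the determinant of the fractional Laplacian in the plane.

Osgood, Phillips, and Sarnak \cite{OPS88} showed that the disk maximizes the determinant of the Dirichlet Laplacian among smooth, simply connected planar domains of given perimeter. Their proof rests on the formula of Polyakov \cite{Po81} and Alvarez \cite{Al83}, which expresses the determinant through the Riemann map. It is natural to ask whether the theorem persists for the restriction $H_\Omega$ of $(-\Delta)^{\alpha/2}$, $0<\alpha<2$, to a domain $\Omega$.

Neither of the standard tools applies to this question. The fractional Laplacian is not covariant under general conformal maps. Symmetrization (see \cite{Lu73}, \cite{BLM01}) bounds heat traces from above, whereas an upper bound for the determinant calls for a lower bound on the heat trace that is exact to three orders as $t\downarrow0$. For $\alpha<2$ the results known to us, due to Blumenthal and Getoor \cite{BG59} and Ba\~nuelos and Kulczycki \cite{BK08}, give two terms of the heat trace and a bounded remainder (see also \cite{BKS09}, \cite{FG16}). This does not even suffice to define the determinant.

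We answer the question affirmatively for all $\alpha\in(0,2]$. If $\Omega$ has perimeter $2\pi\ell$ and inradius $r_0$, and $D_\ell$ is the disk of radius $\ell$, then
\begin{equation}\label{1.1}
\ln\bigg(\frac{\det_\zeta(H_\Omega)}{\det_\zeta(H_{D_\ell})}\bigg)\le-\frac{\alpha^3}{24}\bigg[\frac{\ell}{r_0}-1-\ln\Big(\frac{\ell}{r_0}\Big)\bigg].
\end{equation}
The right-hand side is strictly negative unless $\Omega$ is a disk.

In Section \ref{s2} we express the heat trace through the closed range of a stable bridge and compute its third term. This yields the continuation of the spectral $\zeta$-function to $\Re(s)>-1/2$ and hence the existence of the determinant.

Section \ref{s3} is purely geometric. We sweep out a smooth Jordan domain by its maximal inscribed disks and record their radii in a positive measure, whose mass and first moment recover the perimeter and the area.

In Section \ref{s4} we count stable loops according to the first of these disks that contains them. The result is a lower bound for the heat trace, valid at all times, which by Section \ref{s3} reproduces all three terms of the expansion. The associated relative $\zeta$-function is then a convergent integral of a nonnegative function, and \eqref{1.1} follows (Theorem \ref{t4.3}). The same argument shows that the disk minimizes the $\zeta$-function on $(0,1/\alpha)$ (Theorem \ref{t4.4}). This result and the remainder in \eqref{1.1} appear to be new even for $\alpha=2$.

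We use the following notation. The area, perimeter, and Euler characteristic of $\Omega$ are $|\Omega|$, $|\partial\Omega|$, and $\chi(\Omega)$. The open disk with center $c$ and radius $r$ is $D(c,r)$, and $D_r=D(0,r)$, $D=D_1$. We write $e_\theta=(\cos\theta,\sin\theta)$, $e_\theta^\perp=e_{\theta+\pi/2}$, $x\times y=x_1y_2-x_2y_1$, and $a_+=\max(a,0)$; rotation by $\theta$ is $R_\theta$. For compact $K\subset\bbR^2$ we put
\[
\Omega\ominus K=\{x\in\bbR^2\,|\,x+K\subset\Omega\},\qquad h_K(\theta)=\max_{k\in K}k\cdot e_\theta .
\]
The perimeter and the area of the convex hull $\conv(K)$ are then given by (cf.\ \cite{Sc14})
\begin{equation}\label{1.2}
L(K)=\int_0^{2\pi}d\theta\,h_K(\theta),\qquad S(K)=\frac12\int_0^{2\pi}d\theta\,\big[h_K(\theta)^2-h_K'(\theta)^2\big].
\end{equation}
The letter $C$ denotes constants that depend at most on $\alpha$ and $\Omega$.

\section{Heat Traces, $\zeta$-Functions, and Determinants}\label{s2}

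In this section we derive the three-term expansion of the heat trace. For background on killed stable processes we refer to \cite{BG59}, \cite{BK08}, and for bridges to \cite{FPY93}.

\begin{hypothesis}\label{h2.1}
Let $0<\alpha\le2$, and let $\Omega\subset\bbR^2$ be a nonempty, bounded, open set with $C^\infty$ boundary.
\end{hypothesis}

Given Hypothesis \ref{h2.1}, $H_\Omega$ is the self-adjoint operator in $L^2(\Omega)$ associated with the closure of the form
\[
(2\pi)^{-2}\int_{\bbR^2}d\xi\,|\xi|^\alpha|\widehat f(\xi)|^2,\quad f\in C_0^\infty(\Omega).
\]
Its spectrum consists of eigenvalues $0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$, and we set
\[
Z_\Omega(t)=\tr\big(e^{-tH_\Omega}\big),\quad t>0,\qquad \zeta(s;H_\Omega)=\sum_{j=1}^\infty\lambda_j(\Omega)^{-s},\quad\Re(s)>2/\alpha.
\]

The semigroup $e^{-tH_\Omega}$ is that of the isotropic $\alpha$-stable process $X$, killed upon leaving $\Omega$. The density $p_t$ of $X_t$ (with $X_0=0$) has Fourier transform $e^{-t|\xi|^\alpha}$ and satisfies (cf.\ \cite{BG60})
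\begin{equation}\label{2.1}
p_t(x)=t^{-2/\alpha}p_1(t^{-1/\alpha}x),\qquad 0<p_1(x)\le C(1+|x|)^{-2-\alpha}.
\end{equation}
Let $(Y_\tau)_{0\le\tau\le1}$ be the bridge of $X$ from $0$ to $0$. On a time interval $[0,T]$, $T<1$, its law has density $p_{1-T}(X_T)/p_1(0)$ with respect to that of $X$. The law of $Y$ is invariant under rotations and time reversal, and the increments of $Y$ over the intervals $[(i-1)/n,i/n]$ are exchangeable. We denote by $\sK$ the closure of the range of $Y$, a random compact set containing $0$.

\begin{lemma}\label{l2.2}
Assume Hypothesis \ref{h2.1}. Then
\begin{equation}\label{2.2}
Z_\Omega(t)=p_t(0)\,\bbE\big|\Omega\ominus t^{1/\alpha}\sK\big|,\quad t>0.
\end{equation}
Moreover, $\max_{k\in\sK}|k|$ has finite moments of all orders in $(0,2+\alpha)$, and
\begin{equation}\label{2.3}
\bbE|Y_\tau|^2\le C\tau,\quad 0\le\tau\le1.
\end{equation}
\end{lemma}

\begin{proof}
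The kernel of $e^{-tH_\Omega}$ at $(x,x)$ equals $p_t(0)$ times the probability that the path $x+t^{1/\alpha}Y$ stays in $\Omega$. For a fixed path, the set of such $x$ lies between $\Omega\ominus K$ and $\ol\Omega\ominus K$, where $K=t^{1/\alpha}\sK$. If $x$ belongs to the second set but not the first, then $x+k\in\partial\Omega$ for some $k\in K$, and so $\ol\Omega\ominus K$ has upper density at most $1/2$ at $x$. By Lebesgue's density theorem the two sets have equal measure. This proves \eqref{2.2}.

Let $T$ be the first time at which $|X|>R$. The strong Markov property and \eqref{2.1} give
\[
\bbP\Big(\sup_{\tau<1/2}|Y_\tau|>R\Big)\le p_1(0)^{-1}\,\bbE\big[p_{1-T}(X_T);\,T\le1/2\big]\le CR^{-2-\alpha}.
\]
Time reversal gives the same bound on the second half of the interval, and the assertion about moments follows. In particular, \eqref{2.3} holds for $\tau\ge1/2$. For $\tau\le1/2$ one has
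\[
|x|^2p_{1-\tau}(x)\le C\min(|x|^2,1)\le C\int_{|\xi|\le1}d\xi\,[1-\cos(\xi\cdot x)].
\]
Integration against $p_\tau(x)\,dx$ yields $\bbE|Y_\tau|^2\le C\int_{|\xi|\le1}d\xi\,[1-e^{-\tau|\xi|^\alpha}]\le C\tau$.
\end{proof}

Next we expand the area in \eqref{2.2}. For finite sets $K$, expansions of this type underlie the work of Widom \cite{Wi60} and Roccaforte \cite{Ro84} on convolution operators, and the first-order term for compact $K$ is treated in \cite{KR06}. We need a remainder that is uniform in $K$.

\begin{lemma}\label{l2.3}
Assume Hypothesis \ref{h2.1}. Let $K\subset\bbR^2$ be compact, $0\in K$, and $d=\max_{k\in K}|k|$. Then
\begin{equation}\label{2.4}
\bigg|\frac1{2\pi}\int_0^{2\pi}d\theta\,|\Omega\ominus R_\theta K|-|\Omega|+\frac{|\partial\Omega|}{2\pi}L(K)-\chi(\Omega)S(K)\bigg|\le C\min(d^2,d^3).
\end{equation}
\end{lemma}

\begin{proof}
For any fixed $d_0>0$ and $d\ge d_0$, each term on the left is $O(d^2)$. So let $0<d<d_0$, with $d_0$ small.

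At $z\in\partial\Omega$ let $T$ be the unit tangent, $n$ the inward unit normal, and $\kappa$ the curvature (positive for a disk). The signed distance $\varrho$ to $\partial\Omega$, taken positive in $\Omega$, satisfies
\[
\varrho(z+bn+k)=b+k\cdot n-(\kappa/2)(k\cdot T)^2+O(d^3),\quad 0\le b\le d,\ k\in K.
\]
The function $b\mapsto\min_{k\in K}\varrho(z+bn+k)$ is strictly increasing on $[0,d]$, nonpositive at $0$, and nonnegative at $d$. Hence it has a unique zero
\[
b_*=\max_{k\in K}\big[-k\cdot n+(\kappa/2)(k\cdot T)^2\big]+O(d^3).
\]
All points of $\Omega$ at distance greater than $d$ from $\partial\Omega$ belong to $\Omega\ominus K$, and therefore
\begin{equation}\label{2.5}
|\Omega\ominus K|=|\Omega|-\int_{\partial\Omega}|dz|\,\big[b_*-(\kappa/2)b_*^2\big].
\end{equation}

Rotating $K$ amounts to rotating the frame, so we must average
\[
m(\theta)=\max_{k\in K}\big[k\cdot e_\theta+(\kappa/2)(k\cdot e_\theta^\perp)^2\big]
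\]
over $\theta$. Write $h=h_K$, and let $\theta$ be a point of differentiability of $h$. If $k_\theta\in K$ satisfies $k_\theta\cdot e_\theta=h(\theta)$, then $k_\theta\cdot e_\theta^\perp=h'(\theta)$. Thus $m\ge h+(\kappa/2)h'^2$.

For the opposite bound, choose $\eta\in[0,\pi/2)$ with $\sin\eta=\|\kappa\|_\infty d$, and put
\[
\Delta_\pm=h(\theta\pm\eta)-h(\theta)\cos\eta\mp h'(\theta)\sin\eta=h(\theta\pm\eta)-k_\theta\cdot e_{\theta\pm\eta}\ge0.
\]
Given $k\in K$, write $k\cdot e_\theta=h(\theta)-g$ and $k\cdot e_\theta^\perp=h'(\theta)+q$, where $g\ge0$. The inequalities $k\cdot e_{\theta\pm\eta}\le h(\theta\pm\eta)$ give $|q|\sin\eta\le\Delta_++\Delta_-+g$. Since $|2h'+q|\le2d$, it follows that
\[
k\cdot e_\theta+(\kappa/2)(k\cdot e_\theta^\perp)^2\le h+(\kappa/2)h'^2-g+|q|\sin\eta\le h+(\kappa/2)h'^2+\Delta_++\Delta_-.
\]
The mean of $\Delta_++\Delta_-$ over $\theta$ is $2(1-\cos\eta)$ times the mean of $h$, which is $O(d^3)$. Moreover, $m^2=h^2+O(d^3)$. By \eqref{1.2}, the integrand in \eqref{2.5} therefore has rotational mean $(2\pi)^{-1}[L(K)-\kappa S(K)]+O(d^3)$. An application of $\int_{\partial\Omega}|dz|\,\kappa=2\pi\chi(\Omega)$ completes the proof.
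\end{proof}

The expected area of $\conv(\sK)$ can be found in closed form. The combinatorial identity \eqref{2.7} below belongs to the circle of results of Barndorff-Nielsen and Baxter \cite{BB63}; we derive it from Spitzer's lemma.

\begin{lemma}\label{l2.4}
For $0<\alpha\le2$,
\begin{equation}\label{2.6}
p_1(0)\,\bbE S(\sK)=\alpha^2/24.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\xi_1,\dots,\xi_n\in\bbR^2$, and let $\omega$ be a uniformly distributed permutation of $\{1,\dots,n\}$. Let $K_\omega$ consist of $0$ and the partial sums of $\xi_{\omega(1)},\dots,\xi_{\omega(n)}$. For a cycle $c$ of $\omega$ put $\xi_c=\sum_{i\in c}\xi_i$. By \cite[Theorem 2.2]{Sp56}, for each $e\in\bbR^2$ the random variables $\max_{k\in K_\omega}k\cdot e$ and $\sum_c(\xi_c\cdot e)_+$ have the same law.

For all but finitely many $\theta$, both variables are linear in $e$ near $e_\theta$. Comparing moment generating functions, one sees that their gradients at $e_\theta$ have the same law. These gradients are $h_{K_\omega}(\theta)e_\theta+h_{K_\omega}'(\theta)e_\theta^\perp$ and $\sum_{\xi_c\cdot e_\theta>0}\xi_c$. If $\xi$ and $\xi'$ enclose the angle $\varphi\in[0,\pi]$, then
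\[
\int_{\xi\cdot e_\theta>0,\ \xi'\cdot e_\theta>0}d\theta\,\big[(\xi\cdot e_\theta)(\xi'\cdot e_\theta)-(\xi\cdot e_\theta^\perp)(\xi'\cdot e_\theta^\perp)\big]=|\xi||\xi'|\sin\varphi=|\xi\times\xi'|.
\]
Thus \eqref{1.2} gives $\bbE S(K_\omega)=\frac12\bbE\sum_{c\ne c'}|\xi_c\times\xi_{c'}|$, the sum running over ordered pairs of cycles. For $i+j\le n$, the expected number of such pairs with lengths $(i,j)$ is $1/(ij)$. Applied to the exchangeable increments of $Y$, this yields
\begin{equation}\label{2.7}
\bbE S\big(\{Y_{i/n}\,|\,0\le i\le n\}\big)=\frac12\sum_{i,j\ge1,\ i+j<n}\frac1{ij}\,\bbE\big|Y_{i/n}\times(Y_{(i+j)/n}-Y_{i/n})\big|.
\end{equation}
(The terms with $i+j=n$ vanish because $Y_1=0$.)

For $t_1,t_2,t_3>0$ define
\[
Q(t_1,t_2,t_3)=\int_{\bbR^4}dx\,dy\,|x\times y|\,p_{t_1}(x)p_{t_2}(y)p_{t_3}(x+y).
\]
This function is symmetric and homogeneous of degree $0$. It is continuous by \eqref{2.1}, Young's inequality, and the bound $|x\times y|\le(|x||y||x+y|)^{2/3}$. The expectation on the right of \eqref{2.7} equals $Q(i/n,j/n,1-(i+j)/n)/p_1(0)$, and by \eqref{2.3} it is at most $C(ij)^{1/2}/n$. Let $n\to\infty$ through powers of $2$, using monotone convergence on the left and dominated convergence on the right. After symmetrization in $t_1,t_2,t_3$, one obtains
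\[
p_1(0)\,\bbE S(\sK)=\frac12\int_{t_1+t_2<1}\frac{dt_1\,dt_2}{t_1t_2}\,Q(t_1,t_2,1-t_1-t_2)=\frac16\,\nu\{1<t_1+t_2+t_3<e\},
\]
where
\[
d\nu=|x\times y|\,p_{t_1}(x)p_{t_2}(y)p_{t_3}(x+y)\,dx\,dy\,\frac{dt_1\,dt_2\,dt_3}{t_1t_2t_3}.
\]

The measure $\nu$ is invariant under the dilations $(x,y,t_i)\mapsto(c^{1/\alpha}x,c^{1/\alpha}y,ct_i)$. By Tonelli's theorem, $\nu\{1<\phi<e\}$ therefore has the same value for all positive functions $\phi$ that are homogeneous of degree $1$ under these dilations. We take $\phi=|x|^\alpha$. By \eqref{2.1}, the function $\int_0^\infty dt\,p_t(x)/t$ is radial and homogeneous of degree $-2$, and its integral over $1<|x|^\alpha<e$ is $1$. Hence it equals $\alpha/(2\pi|x|^2)$, and
\[
6p_1(0)\,\bbE S(\sK)=\Big(\frac{\alpha}{2\pi}\Big)^2\int_{\bbR^2}dy\,\frac{|y_2|}{|y|^2|y+(1,0)|^2}=\Big(\frac{\alpha}{2\pi}\Big)^2\int_{\bbR}dy_2\,\frac{2\pi}{1+4y_2^2}=\frac{\alpha^2}{4}.\qedhere
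\]
\end{proof}

\begin{theorem}\label{t2.5}
Assume Hypothesis \ref{h2.1}, and set $a_0=p_1(0)$, $a_1=p_1(0)\,\bbE L(\sK)/(2\pi)$. Then
\begin{equation}\label{2.8}
\Big|Z_\Omega(t)-a_0|\Omega|t^{-2/\alpha}+a_1|\partial\Omega|t^{-1/\alpha}-\frac{\alpha^2}{24}\chi(\Omega)\Big|\le Ct^{1/2},\quad t>0.
\end{equation}
Consequently, $\Gamma(s)\zeta(s;H_\Omega)$ extends meromorphically to $\Re(s)>-1/2$, with at most simple poles at $2/\alpha$, $1/\alpha$, $0$ and no others. The residues are $a_0|\Omega|$, $-a_1|\partial\Omega|$, and $\alpha^2\chi(\Omega)/24$, respectively. In particular, $\zeta(\,\cdot\,;H_\Omega)$ is analytic at $0$, and
\begin{equation}\label{2.9}
\zeta(0;H_\Omega)=\alpha^2\chi(\Omega)/24.
\end{equation}
\end{theorem}

\begin{proof}
Since the law of $\sK$ is rotation invariant, we may insert \eqref{2.4} into \eqref{2.2}. The bound $\min(d^2,d^3)\le d^{2+\alpha/2}$ and Lemmas \ref{l2.2} and \ref{l2.4} then give \eqref{2.8}. The remaining assertions follow from $\Gamma(s)\zeta(s;H_\Omega)=\int_0^\infty dt\,t^{s-1}Z_\Omega(t)$ and the exponential decay of $Z_\Omega$.
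\end{proof}

We can now define
\[
{\det}_\zeta(H_\Omega)=\exp\big(-\zeta'(0;H_\Omega)\big).
\]
Since $\lambda_j(D_r)=r^{-\alpha}\lambda_j(D)$, relation \eqref{2.9} implies
\begin{equation}\label{2.10}
\zeta(s;H_{D_r})=r^{\alpha s}\zeta(s;H_D),\qquad {\det}_\zeta(H_{D_r})=r^{-\alpha^3/24}\,{\det}_\zeta(H_D).
\end{equation}

\begin{remark}\label{r2.6}
For $\alpha=2$, \eqref{2.8} contains the term $\chi(\Omega)/6$ predicted by Kac \cite{Ka66} and established by McKean and Singer \cite{MS67}. Its relation to the convex hull of the Brownian bridge appears in Goldman \cite{Go96}. For the connection between Brownian loops and determinants we refer to \cite{APPS22}.\hfill$\diamond$
\end{remark}

\section{Inscribed Disks in Smooth Jordan Domains}\label{s3}

From here on we strengthen Hypothesis \ref{h2.1} as follows.

\begin{hypothesis}\label{h3.1}
Let $0<\alpha\le2$, and let $\Omega\subset\bbR^2$ be the interior of a $C^\infty$ Jordan curve. Denote its inradius by $r_0$, and put $P=|\partial\Omega|$ and $\ell=P/(2\pi)$.
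\end{hypothesis}

The centers of the maximal disks in $\Omega$ form its medial axis, for which we refer to \cite{CCM97}. Bishop \cite{Bi10} uses the associated foliation of $\Omega$ by circular arcs. We will need no structure theory of the medial axis, since we order the disks by their points of tangency.

Let $z(\sigma)$, $\sigma\in\bbR/P\mathbb{Z}$, be the counterclockwise arclength parametrization of $\partial\Omega$, with tangent $T(\sigma)$, inward normal $n(\sigma)$, and curvature $\kappa(\sigma)$. Let $B_\sigma=D(c(\sigma),r(\sigma))$ be the largest disk in $\Omega$ tangent to $\partial\Omega$ at $z(\sigma)$, so that $c=z+rn$. We place the origin of the parameter so that $r(0)=r_0$. One has
\begin{equation}\label{3.1}
\frac1{r(\sigma)}=\max_{\sigma'}k(\sigma,\sigma'),\qquad k(\sigma,\sigma')=\frac{2[z(\sigma')-z(\sigma)]\cdot n(\sigma)}{|z(\sigma')-z(\sigma)|^2}.
\end{equation}
The function $k$ extends smoothly across the diagonal, with
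\begin{equation}\label{3.2}
k(\sigma,\sigma')=\kappa(\sigma)+\tfrac13\kappa'(\sigma)(\sigma'-\sigma)+O\big((\sigma'-\sigma)^2\big).
\end{equation}
Hence $r$ and $c$ are Lipschitz, and $0<\min r\le r\le r_0$. The points of $\partial B_\sigma\cap\partial\Omega$ will be called the \emph{contact points} of $B_\sigma$.

Each $y\in\Omega$ lies in some $B_\sigma$, namely the one tangent at a boundary point nearest to $y$. We introduce the time at which $y$ is first covered,
\begin{equation}\label{3.3}
u(y)=\inf\{\sigma\in[0,P)\,|\,y\in B_\sigma\},\quad y\in\Omega,
\end{equation}
and note that $y\in\partial B_{u(y)}$ whenever $y\notin B_0$.

Next, let $\Sigma$ be the Borel set of those $\sigma\in(0,P)$ at which $r$ is differentiable and for which no point of $z([0,\sigma))$ is a contact point of $B_\sigma$. Wherever $r$ is differentiable, the normal velocity of the circle $\partial B_\sigma$ at the point $\Psi(\sigma,\theta)=c(\sigma)+r(\sigma)e_\theta$ is
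\[
w(\sigma,\theta)=r'(\sigma)+c'(\sigma)\cdot e_\theta.
\]
Thus $w(\sigma,\theta)$ is the derivative at $b=\sigma$ of the function
\[
F_y(b)=r(b)-|y-c(b)|,\qquad y=\Psi(\sigma,\theta),
\]
which is positive precisely when $y\in B_b$. The map $\Psi$ is Lipschitz, with Jacobian $r|w|$. Finally, put
\[
W=\{(\sigma,\theta)\in\Sigma\times[0,2\pi)\,|\,w(\sigma,\theta)>0\}.
\]

\begin{lemma}\label{l3.2}
Assume Hypothesis \ref{h3.1}. Then $\Psi$ maps $W$ injectively onto a subset of full measure of $\Omega\setminus B_0$, and $u(\Psi(\sigma,\theta))=\sigma$ for $(\sigma,\theta)\in W$.
\end{lemma}

\begin{proof}
Let $N$ be the image under $\Psi$ of the set of points $(\sigma,\theta)$ at which $r'(\sigma)$ fails to exist or $w(\sigma,\theta)=0$. By the area formula (see, e.g., \cite[Ch.~3]{EG92}), $N$ is a null set.

Take $y\in\Omega\setminus(\ol{B_0}\cup N)$. Then $\sigma=u(y)\in(0,P)$ and $y=\Psi(\sigma,\theta)$ for some $\theta$. Since $F_y\le0$ on $[0,\sigma]$ and $y\notin N$, we have $w(\sigma,\theta)>0$. Suppose that $z(b)$ were a contact point of $B_\sigma$ for some $b\in[0,\sigma)$. Maximality of both disks would give $B_b=B_\sigma$, and so $F_y(b)=0$. Then $b\neq0$, and $b$ would be a local maximum of $F_y$, contrary to $y\notin N$. Hence $\sigma\in\Sigma$ and $y\in\Psi(W)$.

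Conversely, let $(\sigma,\theta)\in W$ and $y=\Psi(\sigma,\theta)$. Then $y\in B_b$ for all $b$ slightly larger than $\sigma$, so $y\in\Omega$ and $u(y)\le\sigma$. It remains to show that
\begin{equation}\label{3.4}
y\notin B_b,\quad 0\le b<\sigma,
\end{equation}
since this gives $y\notin B_0$, $u(y)=\sigma$, and injectivity.

If $q$ is a contact point of $B_\sigma$, then $F_q\le0=F_q(\sigma)$, so $w(\sigma,\cdot)$ vanishes at the angle corresponding to $q$. Being a nonzero trigonometric polynomial of degree at most one, $w(\sigma,\cdot)$ has at most two zeros.

Suppose that $z(\sigma)$ were the only contact point. Then the maximum in \eqref{3.1} is attained at $\sigma'=\sigma$, so $r(\sigma)\kappa(\sigma)=1$, and $\kappa'(\sigma)=0$ by \eqref{3.2}. As the nonnegative function $1/r-\kappa$ vanishes at $\sigma$, also $r'(\sigma)=0$. But then $c'=(1-\kappa r)T+r'n$ vanishes at $\sigma$, and $w(\sigma,\cdot)\equiv0$, a contradiction.

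So there are exactly two contact points, $z(\sigma)$ and $z(\sigma^*)$, and $\sigma<\sigma^*<P$ because $\sigma\in\Sigma$. They divide $\partial B_\sigma$ into two open arcs $\gamma_\pm\subset\Omega$ on which $\pm w>0$. The chord joining the contact points divides $\Omega$ into two Jordan domains, each containing one of these arcs. Let $\Omega'$ be the one whose boundary contains $z([0,\sigma))$.

For $0\le b<\sigma$, the set $B_b\setminus\ol{B_\sigma}$ is connected, avoids the chord, and has $z(b)$ in its closure. It is therefore contained in $\Omega'$, and so
\[
B_b\cap\partial B_\sigma\subset\Omega',\quad 0\le b<\sigma.
\]
A point of $\gamma_-$ lies in $B_b$ for $b$ slightly smaller than $\sigma$. Hence $\gamma_-\subset\Omega'$ and $\gamma_+\cap\Omega'=\emptyset$. Since $y\in\gamma_+$, this proves \eqref{3.4}.
\end{proof}

We define a positive measure $\mu$, with compact support in $(0,r_0]$, by
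\begin{equation}\label{3.5}
\int d\mu(r)\,f(r)=\int_{\Omega\setminus B_0}dy\,\frac{f(r(u(y)))}{2\pi r(u(y))},\quad f\in C((0,r_0]).
\end{equation}

\begin{theorem}\label{t3.3}
Assume Hypothesis \ref{h3.1}. Then
\begin{equation}\label{3.6}
r_0^2+2\int d\mu(r)\,r=|\Omega|/\pi,\qquad r_0+\int d\mu(r)=\ell.
\end{equation}
In particular, $\ell\ge r_0$, with equality if and only if $\Omega$ is a disk.
\end{theorem}

\begin{proof}
The first identity is immediate from \eqref{3.5}. Put $J(\sigma)=\int_0^{2\pi}d\theta\,w(\sigma,\theta)_+$. Lemma \ref{l3.2} and the area formula give
\begin{equation}\label{3.7}
2\pi\int d\mu(r)=\int_\Sigma d\sigma\,J(\sigma),\qquad |\Omega|=\pi r_0^2+\int_\Sigma d\sigma\,r(\sigma)J(\sigma).
\end{equation}
These integrals do not depend on the parametrization of the boundary.

For small $\varepsilon>0$, the set $\Omega_\varepsilon=\{x\in\Omega\,|\,\dist(x,\partial\Omega)>\varepsilon\}$ again satisfies Hypothesis \ref{h3.1}, with boundary curve $z+\varepsilon n$. One has $D(c,\rho)\subset\Omega_\varepsilon$ if and only if $D(c,\rho+\varepsilon)\subset\Omega$. Hence the maximal disks of $\Omega_\varepsilon$ are $D(c(\sigma),r(\sigma)-\varepsilon)$, and their contact points have the same parameters as before. Thus $\Sigma$, $w$, and $J$ are unchanged, and the second formula in \eqref{3.7} for $\Omega_\varepsilon$ reads
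\[
|\Omega|-\varepsilon P+\pi\varepsilon^2=|\Omega_\varepsilon|=\pi(r_0-\varepsilon)^2+\int_\Sigma d\sigma\,[r(\sigma)-\varepsilon]J(\sigma).
\]
Comparing the coefficients of $\varepsilon$ gives the second identity in \eqref{3.6}. Finally, $\ell=r_0$ holds if and only if $\mu=0$, that is, if and only if $\Omega=B_0$.
\end{proof}

\section{Isoperimetric Inequalities for Determinants and $\zeta$-Functions}\label{s4}

We now combine the two preceding sections, starting with a lower bound for the heat trace in terms of disks alone. We note that
\[
Z_{D_r}(t)=\sum_{j=1}^\infty\exp\big(-tr^{-\alpha}\lambda_j(D)\big)
\]
is smooth and increasing in $r>0$ and tends to $0$ as $r\downarrow0$.

\begin{theorem}\label{t4.1}
Assume Hypothesis \ref{h3.1}. Then
\begin{equation}\label{4.1}
E_\Omega(t):=Z_\Omega(t)-Z_{D_{r_0}}(t)-\int d\mu(r)\,\frac{\partial Z_{D_r}(t)}{\partial r}\ge0,\quad t>0.
\end{equation}
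\end{theorem}

\begin{proof}
Fix $t>0$. On the space of nonempty compact subsets of $\bbR^2$ consider the measure
\[
\Lambda(\,\cdot\,)=p_t(0)\int_{\bbR^2}dx\,\bbP\big(x+t^{1/\alpha}\sK\in\,\cdot\,\big).
\]
It is invariant under translations and rotations. By \eqref{2.2}, $\Lambda\{K\,|\,K\subset U\}=Z_U(t)$ for $U=\Omega$ and for every disk $U$.

Let $c\in\bbR^2$. For a fixed compact set $K_0$, the convex function $x\mapsto\max_{k\in K_0}|x+k-c|$ is differentiable almost everywhere, and at a point of differentiability the maximizer $k$ is unique. Hence $\Lambda$-almost every $K$ has a unique point $f_c(K)$ farthest from $c$. For such $K$ one has $K\subset D(c,r)$ if and only if $f_c(K)\in D(c,r)$. The image of $\Lambda$ under $f_c$ is thus invariant under rotations about $c$ and assigns the mass $Z_{D_r}(t)$ to $D(c,r)$. Consequently, for Borel sets $A\subset\bbR^2$,
\begin{equation}\label{4.2}
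\Lambda\{K\,|\,f_c(K)\in A\}=\int_Ady\,g(|y-c|),\qquad g(r)=\frac1{2\pi r}\frac{\partial Z_{D_r}(t)}{\partial r}\ge0.
\end{equation}

For $n\ge2$ and $0\le j<n$ put $\sigma_j=jP/n$ and
\[
A_j=B_{\sigma_j}\setminus\bigcup_{i<j}B_{\sigma_i},\qquad \mathcal E_j=\{K\,|\,f_{c(\sigma_j)}(K)\in A_j\}.
\]
If $K\in\mathcal E_j$, then $K\subset B_{\sigma_j}\subset\Omega$, while $K\not\subset B_{\sigma_i}$ for all $i<j$. The sets $\mathcal E_j$ are therefore pairwise disjoint, and \eqref{4.2} gives
\begin{equation}\label{4.3}
Z_\Omega(t)\ge Z_{D_{r_0}}(t)+\sum_{j=1}^{n-1}\int_{A_j}dy\,g\big(|y-c(\sigma_j)|\big).
\end{equation}

Let $y\in\Omega\setminus B_0$. The set $\{\sigma\in(0,P)\,|\,y\in B_\sigma\}$ is open and nonempty. So for all large $n$ there is a unique $j$ with $y\in A_j$, and $\sigma_j\to u(y)$ as $n\to\infty$. Hence
\[
|y-c(\sigma_j)|\to|y-c(u(y))|=r(u(y)).
\]
Since $g$ is continuous and nonnegative, Fatou's lemma turns \eqref{4.3} into
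\[
Z_\Omega(t)\ge Z_{D_{r_0}}(t)+\int_{\Omega\setminus B_0}dy\,g\big(r(u(y))\big).
\]
By \eqref{3.5}, this is \eqref{4.1}.
\end{proof}

The Mellin transform of $E_\Omega$ is, up to a factor $\Gamma(s)$, a relative $\zeta$-function in the spirit of M\"uller \cite{Mu98}. To describe it we introduce the entire function
\begin{equation}\label{4.4}
M(p)=r_0^p+p\int d\mu(r)\,r^{p-1}.
\end{equation}
By Theorem \ref{t3.3},
\begin{equation}\label{4.5}
M(2)=|\Omega|/\pi,\qquad M(1)=\ell,\qquad M(0)=1.
\end{equation}

\begin{theorem}\label{t4.2}
Assume Hypothesis \ref{h3.1}. Then
\begin{equation}\label{4.6}
\Gamma(s)\big[\zeta(s;H_\Omega)-M(\alpha s)\zeta(s;H_D)\big]=\int_0^\infty dt\,t^{s-1}E_\Omega(t),\quad\Re(s)>-1/2.
\end{equation}
The integral converges absolutely, and all singularities of the left-hand side in this half-plane are removable.
\end{theorem}

\begin{proof}
For $\Re(s)>2/\alpha$, termwise integration and \eqref{2.10} give \eqref{4.6}. By Theorem \ref{t2.5}, the left-hand side is meromorphic in $\Re(s)>-1/2$, with at most simple poles at $2/\alpha$, $1/\alpha$, and $0$. The residues there are
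\[
a_0\big[|\Omega|-\pi M(2)\big],\qquad -a_1\big[P-2\pi M(1)\big],\qquad (\alpha^2/24)\big[1-M(0)\big],
\]
and all three vanish by \eqref{4.5}.

Since $E_\Omega$ decays exponentially, $\int_1^\infty dt\,t^{s-1}E_\Omega(t)$ is entire. Hence $\int_0^1dt\,t^{s-1}E_\Omega(t)$ continues analytically to $\Re(s)>-1/2$. By Landau's theorem (see \cite[Theorem II.5b]{Wi41}), the Laplace transform of a nonnegative function is singular at the real point of its line of convergence. As $E_\Omega\ge0$, the integral therefore converges for $\Re(s)>-1/2$, and \eqref{4.6} persists there.
\end{proof}

Our main result is the case $s=0$ of \eqref{4.6}.

\begin{theorem}\label{t4.3}
Assume Hypothesis \ref{h3.1}. Then
\begin{equation}\label{4.7}
\ln\bigg(\frac{\det_\zeta(H_\Omega)}{\det_\zeta(H_D)}\bigg)=-\frac{\alpha^3}{24}\bigg[\ln(r_0)+\int\frac{d\mu(r)}{r}\bigg]-\int_0^\infty\frac{dt}{t}\,E_\Omega(t).
\end{equation}
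In particular, inequality \eqref{1.1} holds, and
\begin{equation}\label{4.8}
{\det}_\zeta(H_\Omega)\le{\det}_\zeta(H_{D_\ell}),
\end{equation}
with equality if and only if $\Omega$ is a disk.
\end{theorem}

\begin{proof}
By \eqref{2.9}, the left-hand side of \eqref{4.6} takes at $s=0$ the value
\[
\zeta'(0;H_\Omega)-\zeta'(0;H_D)-(\alpha^3/24)M'(0).
\]
Since $M'(0)=\ln(r_0)+\int d\mu(r)/r$, this proves \eqref{4.7}.

The measure $\mu$ has mass $\ell-r_0$ and is supported in $(0,r_0]$, so
\[
M'(0)\ge\ln(r_0)+\frac{\ell-r_0}{r_0}=\ln(\ell)+\bigg[\frac{\ell}{r_0}-1-\ln\Big(\frac{\ell}{r_0}\Big)\bigg].
\]
Together with $E_\Omega\ge0$ and \eqref{2.10}, this gives \eqref{1.1}. The last bracket is nonnegative and vanishes only for $\ell=r_0$, which by Theorem \ref{t3.3} characterizes disks.
\end{proof}

The same identity controls the $\zeta$-function between the origin and its first pole.

\begin{theorem}\label{t4.4}
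Assume Hypothesis \ref{h3.1}, and let $0<s<1/\alpha$. Then
\begin{equation}\label{4.9}
\zeta(s;H_\Omega)\ge\zeta(s;H_{D_\ell})>0,
\end{equation}
with equality in the first inequality if and only if $\Omega$ is a disk.
\end{theorem}

\begin{proof}
We first show that $\zeta(s;H_D)>0$. For compact $K$ containing $0$, put
\[
G(r;K)=|D_r\ominus K|-\pi r^2+rL(K),\quad r>0.
\]
By \eqref{2.2} and \eqref{2.8},
\begin{equation}\label{4.10}
\Gamma(s)\zeta(s;H_D)=\int_0^\infty dt\,t^{s-1}p_t(0)\,\bbE G\big(1;t^{1/\alpha}\sK\big),\quad 0<s<1/\alpha,
\end{equation}
and $p_t(0)\,\bbE G(1;t^{1/\alpha}\sK)\to\alpha^2/24$ as $t\downarrow0$. So it suffices to prove $G\ge0$.

The convex function $\phi(x)=\max_{k\in K}|x+k|$ satisfies $|\nabla\phi|=1$ almost everywhere, and $D_r\ominus K=\{\phi<r\}$. By the coarea formula, $|D_r\ominus K|$ is locally absolutely continuous in $r$, with derivative equal to the perimeter of $D_r\ominus K$. For $r>r_*=\min\phi$ this perimeter is at most $2\pi r-L(K)$. Indeed, $(D_r\ominus K)+\conv(K)\subset D_r$, and the perimeter of planar convex sets is monotone and additive under Minkowski sums.

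Thus $G(\,\cdot\,;K)$ is nonincreasing on $[r_*,\infty)$. By Lemma \ref{l2.3}, $G(r;K)=r^2G(1;K/r)$ tends to $S(K)\ge0$ as $r\to\infty$. Hence $G\ge0$ on $[r_*,\infty)$. On $[0,r_*]$ the function $G=rL(K)-\pi r^2$ is concave and nonnegative at both endpoints. This proves $G\ge0$.

Now let $p=\alpha s\in(0,1)$. Since $\supp(\mu)\subset(0,r_0]$ and $r^p$ is strictly concave,
\[
M(p)\ge r_0^p+pr_0^{p-1}(\ell-r_0)\ge\ell^p,
\]
and the second inequality is strict unless $\ell=r_0$. By \eqref{4.6} and \eqref{2.10},
\[
\zeta(s;H_\Omega)\ge M(p)\zeta(s;H_D)\ge\ell^p\zeta(s;H_D)=\zeta(s;H_{D_\ell}).\qedhere
\]
\end{proof}

\begin{example}\label{e4.5}
For the Dirichlet Laplacian, $\alpha=2$, inequality \eqref{1.1} reads
\[
{\det}_\zeta(H_\Omega)\le\big[(\ell/r_0)\,e^{1-\ell/r_0}\big]^{1/3}\,{\det}_\zeta(H_{D_\ell}),
\]
which sharpens the result of \cite{OPS88}. For the generator of the Cauchy process, $\alpha=1$, the exponent $1/3$ is replaced by $1/24$, and the constant term of the heat trace is $\chi(\Omega)/24$.
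\end{example}

\begin{remark}\label{r4.6}
$(i)$ By \eqref{2.10} and the classical isoperimetric inequality, the disk is also the unique maximizer of $\det_\zeta(H_\Omega)$ among domains of given area that satisfy Hypothesis \ref{h3.1}.

$(ii)$ The spectrum of $H_\Omega$ determines $\ell$ and $\det_\zeta(H_\Omega)$. By \eqref{1.1} it therefore provides an explicit positive lower bound for the inradius.

$(iii)$ Smoothness of the boundary cannot be dropped. For $\alpha=2$, the determinant is unbounded above on triangles of fixed area; see Kalvin \cite{Ka26}.

$(iv)$ The proof of Theorem \ref{t4.1} uses the positivity of $\Lambda$ and hence $\alpha\le2$, and Section \ref{s3} is specific to the plane. We make no claim for $\alpha>2$ or in higher dimensions.\hfill$\diamond$
\end{remark}

For isoperimetric inequalities for $\zeta$-functions in the half-plane of convergence we refer to \cite{Lu73} and \cite{LM98}. A comparison of general planar regions with disks, based on strong subadditivity, is used for entanglement entropies in \cite{BCLM21}.

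\end{document}
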